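\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\tri}{\hfill$\triangle$}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Piecewise smooth Lyapunov functions and repulsive stabilizing feedbacks for nonholonomic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

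\begin{abstract}
We prove that every smooth driftless control system satisfying H\"ormander's condition on a connected manifold admits a smooth repulsive stabilizing feedback: a globally stabilizing feedback that is smooth outside a closed negligible set, which solutions leave at once and never meet again. This answers a question left open by Rifford and by Rifford and Tr\'elat, whose results restrict either the dimension or the singular minimizers. Away from the target, our singular set is locally contained in finitely many hypersurfaces. The proof builds a Lyapunov function with locally finitely many smooth pieces, so that the feedback and the decrease condition need to be prescribed only on a dense set.
\end{abstract}

\section{Introduction}

The object of this paper is the driftless control system
\begin{equation}\label{eq:sys}
\dot x=f(x)w:=\sum_{i=1}^m w_if_i(x),\qquad x\in M,\quad w\in\R^m,
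\end{equation}
where $M$ is a connected smooth manifold of dimension $n\ge2$, without boundary. The smooth vector fields $f_1,\dots,f_m$ are assumed throughout to satisfy \emph{H\"ormander's condition}: together with their iterated Lie brackets, they span $T_xM$ at every $x$. Two classical facts frame the problem of stabilizing a point $\bar x\in M$ by a feedback $w=k(x)$.
\begin{itemize}[leftmargin=*]
\item By the Chow--Rashevskii theorem, any two points of a connected open set $O\subset M$ can be joined, within $O$, by finitely many arcs of integral curves of the fields $\pm f_i$; see \cite[Chapter 3]{ABB}.
\item If the vectors $f_i(\bar x)$ are independent and $m<n$, then no continuous feedback asymptotically stabilizes $\bar x$. Nor does a locally bounded discontinuous one, if solutions are taken in the sense of Filippov; see \cite{Bro83,Rya94,CR94}.
\end{itemize}

Static stabilizing feedbacks do exist for other notions of solution. Examples are the sampled feedbacks of \cite{CLSS97}, the patchy feedbacks of \cite{AB99}, and the feedbacks derived from semiconcave control-Lyapunov functions in \cite{Rif02,Rif05}. In these constructions a solution may cross the discontinuities or travel along them. Rifford \cite{Rif04} introduced a stronger requirement. A \emph{smooth repulsive stabilizing} (SRS) feedback is smooth outside a closed negligible set, and solutions do not visit that set at any positive time. All closed-loop motions are then smooth, and the discontinuity affects only the choice made at the initial instant.

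The known existence results need more than H\"ormander's condition. Rifford \cite{Rif06} constructed local SRS feedbacks in dimension three, using the classification of singularities of semiconcave functions of two variables. Rifford and Tr\'elat \cite{RT09} obtained global ones for distributions of constant rank that carry a metric with no nontrivial singular minimizing path, and for Martinet distributions in dimension three. Their feedback is the optimal synthesis of a Bolza problem. The assumption on singular paths cannot always be met by changing the metric, as Example~\ref{ex:engel} recalls. To our knowledge, it has remained open whether H\"ormander's condition alone suffices, even locally when $n\ge4$.

We show that it suffices, globally and in every dimension. The starting point is an idea of Della Rossa, Goebel, Tanwani and Zaccarian \cite{DGTZ}. If a Lyapunov function is locally generated by \emph{finitely many} smooth pieces, then its derivative along a solution is the derivative of one piece, and a pigeonhole argument carries information from a dense set to the points of nondifferentiability. Their theorem assumes inner semicontinuous dynamics, which for a feedback means continuity and is unavailable here. We ask instead that all pieces solve one Hamilton--Jacobi equation. The gap between each piece and the minimum of the pieces is then monotone along solutions, and this forces solutions into the dense set where only one piece is active.

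As in \cite{RT09}, our function is a value function. Its target, however, is not $\bar x$. It is the boundary of a thin region with tip at $\bar x$, inside which a smooth feedback already works, and the control is switched off on that boundary. All minimizers are therefore normal extremals. A generic running cost prevents them from having singular subarcs, and a piecewise quadratic terminal cost removes focal points and produces the finite structure.

Section~\ref{sec:prelim} contains the definitions and an example of what can go wrong. Section~\ref{sec:main} states the main result and proves that the finite structure implies repulsion. Section~\ref{sec:funnel} constructs the running cost and the region around the target, and Section~\ref{sec:global} constructs the Lyapunov function. The proof is completed in Section~\ref{sec:appl}.

\textbf{Notation:} Smooth means $C^\infty$. We embed $M$ as a closed submanifold of some $\R^{n'}$, and $|\cdot|$ is the Euclidean norm. We set $N:=M\setminus\{\bar x\}$, which is connected. Closures and interiors of subsets of $N$ are taken in $N$. For $p\in T_x^*M$ we write $f^*p:=(\inp{p}{f_i(x)})_{i=1}^m\in\R^m$. The derivative of a function $G$ along a vector field $X$ is $XG$.

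\section{Repulsive and non-repulsive discontinuities}\label{sec:prelim}

\subsection{Background}

Let $k:M\to\R^m$ be Borel and locally bounded. A \emph{solution} of
\begin{equation}\label{eq:cl}
\dot x=f(x)k(x)
\end{equation}
is a locally absolutely continuous curve, defined on an interval starting at $0$, that satisfies \eqref{eq:cl} almost everywhere.

\begin{definition}
The point $\bar x$ is \emph{uniformly globally asymptotically stable (UGAS)} for \eqref{eq:cl} if a solution starts at every point, all maximal solutions are defined on $[0,\infty)$, and for each neighborhood $U$ of $\bar x$:
\begin{itemize}[leftmargin=*]
\item all solutions starting close enough to $\bar x$ remain in $U$;
\item for each compact $Q\subset M$ there is $T$ such that the solutions starting in $Q$ remain in a common compact set and lie in $U$ for $t\ge T$.\tri
\end{itemize}
\end{definition}

\begin{definition}[SRS feedback; \cite{Rif04,RT09}]
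The map $k$ is an \emph{SRS feedback} at $\bar x$ if $\bar x$ is UGAS for \eqref{eq:cl} and there is a closed set $S\subset N$ of measure zero such that
\begin{itemize}[leftmargin=*]
\item $k$ is smooth on $N\setminus S$;
\item every solution with $x(0)\neq\bar x$ satisfies $x(t)\in N\setminus S$ for all $t>0$.\tri
\end{itemize}
\end{definition}

\subsection{Branches of a Hamilton--Jacobi equation}\label{sec:branches}

On an open set $O\subset M$, consider smooth maps $g:O\to\R^m$, $\sigma:O\to[0,1]$, $\theta:O\to(0,\infty)$ and $\varphi=(\varphi_0,\hat\varphi):O\to\R\times\R^m$ with $|\varphi|\le1$. They define an auxiliary system and a running cost,
\begin{equation}\label{eq:aux}
\dot x=F(x,u):=f(x)\big(g(x)+\sigma(x)u\big),\qquad
L(x,u):=\theta(x)\big(3+\varphi_0(x)+\inp{\hat\varphi(x)}{u}+\tfrac12|u|^2\big).
\end{equation}
For every such $\varphi$,
\begin{equation}\label{eq:Lbounds}
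\tfrac14\theta\,(1+|u|^2)\le L\le5\theta\,(1+|u|^2).
\end{equation}
Let $H(x,p):=\min_{u\in\R^m}\{\inp{p}{F(x,u)}+L(x,u)\}$. The minimizing $u$ and the corresponding input of \eqref{eq:sys} are
\[
u^*(x,p)=-\hat\varphi-\frac{\sigma}{\theta}f^*p,\qquad w^*(x,p)=g+\sigma u^*(x,p).
\]
Since $H=\inp{f^*p}{g}+\theta(3+\varphi_0)-|\sigma f^*p+\theta\hat\varphi|^2/(2\theta)$, we have
\begin{equation}\label{eq:quad}
H(x,p+\eta)=H(x,p)+\inp{\eta}{f(x)w^*(x,p)}-\frac{\sigma^2}{2\theta}|f^*\eta|^2 .
\end{equation}

An \emph{extremal} is a solution of $\dot x=H_p$, $\dot p=-H_x$. A \emph{branch} is a smooth function $W$ on an open subset of $O$ with $H(x,dW(x))=0$. It defines a smooth feedback $k_W:=w^*(\cdot,dW)$ and a vector field $X_W:=fk_W$. If $\gamma$ is an integral curve of $X_W$, then $(\gamma,dW\circ\gamma)$ is an extremal. For branches $W$ and $W'$, the definition of $H$ and \eqref{eq:quad} give
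\begin{align}
X_WW&=-L(\cdot,u^*(\cdot,dW))<0,\label{eq:decrease}\\
X_W(W'-W)&=\frac{\sigma^2}{2\theta}\,|f^*d(W'-W)|^2\ge0.\label{eq:gap}
\end{align}
The following property will make the monotonicity in \eqref{eq:gap} strict.

\begin{definition}\label{def:regular}
The Hamiltonian $H$ is \emph{regular} if no extremal $(x,p)$ on a nontrivial interval, with $\sigma(x)>0$ and $\dot x\ne0$, admits a nowhere vanishing curve of covectors $\eta(t)\in T^*_{x(t)}M$ such that
\begin{equation}\label{eq:singular}
f^*\eta=0,\qquad \dot\eta=-\sum_{i=1}^m w_i^*(x,p)\,\eta\,Df_i(x).
\end{equation}
The second equation is written in local coordinates.\tri
\end{definition}

\begin{lemma}\label{lem:rigid}
Let $H$ be regular, let $W$ be a branch, and let $\gamma$ be an integral curve of $X_W$ in $\{\sigma>0\}$, defined on a nontrivial interval.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $G$ is smooth, and $f^*dG=0$ and $d(X_WG)=0$ at the points of $\gamma$, then $dG=0$ at these points.
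\item If $W'$ is a branch and $W'-W$ is constant along $\gamma$, then $dW'=dW$ at the points of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:decrease}, $\dot\gamma\neq0$. In (a), the covector $\eta:=dG\circ\gamma$ satisfies $\dot\eta=d(X_WG)-\eta\,DX_W=-\eta\,DX_W$. The terms containing derivatives of $k_W$ vanish because $f^*\eta=0$, so \eqref{eq:singular} holds. By linearity $\eta$ vanishes everywhere or nowhere, and regularity excludes the second case. In (b), the nonnegative function in \eqref{eq:gap} vanishes on $\gamma$, and hence so does its differential. Thus (a) applies to $G=W'-W$.
\end{proof}

\subsection{Counterexample: sliding along a singular curve}

\begin{example}[Violating regularity]
On $\R^3$ take $f_1=\partial_1$ and $f_2=\partial_2+x_1^2\partial_3$, with $\sigma=\theta=1$, $g=0$ and $\varphi=0$. Branches are the solutions of $|f^*dW|^2=6$. Near the origin there are two branches $W_\pm$ with $W_\pm=\pm x_3$ on $\{x_2=0\}$ and $dW_\pm(0)=(0,-\sqrt6,\pm1)$. Both extremals through the origin have constant covector and project to $x(t)=(0,\sqrt6\,t,0)$. Along this curve the two branches have the same value and the same feedback, but different differentials. The curve therefore stays in the set where $\min\{W_+,W_-\}$ is not differentiable. Finitely many pieces alone do not give repulsion.\tri
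\end{example}

\section{Main result}\label{sec:main}

\begin{theorem}\label{thm:main}
Under H\"ormander's condition, system \eqref{eq:sys} admits an SRS feedback $k$ at every $\bar x\in M$. It can be chosen so that $|k(x)|\le|x-\bar x|$ and so that, near each point of $N$, the set $S$ is contained in finitely many smooth hypersurfaces and $k$ is a selection of finitely many smooth maps.
\end{theorem}

The closed loop will have two phases. The first one ends upon reaching a region of the following kind, a variant of the patches of \cite{AB99}.

\begin{definition}[Funnel]
A \emph{funnel} is a pair $(K,k_0)$, where $K\subset N$ is a nonempty closed $n$-dimensional submanifold with smooth boundary $\Sigma$, the map $k_0:N\to\R^m$ is smooth, and $X_0:=fk_0$ satisfies:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $X_0$ points strictly into $K$ along $\Sigma$;
\item solutions of $X_0$ starting in $K$ are defined on $[0,\infty)$ and tend to $\bar x$, uniformly on compact subsets of $K$;
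\item for each neighborhood $U$ of $\bar x$, solutions starting in $K$ close enough to $\bar x$ remain in $U$.\tri
\end{enumerate}
\end{definition}

Given a funnel, put $\Omega:=N\setminus K$, so that $\Ob=\Omega\cup\Sigma$. We call the data of Section~\ref{sec:branches}, and their Hamiltonian, \emph{adapted} to the funnel if $O=N$, $g=k_0$ and $\{\sigma=0\}=K$. In that case a solution of $X_0$ in $K$ solves \eqref{eq:aux} for every control. By uniqueness, for locally integrable controls,
\begin{equation}\label{eq:trap}
\text{a trajectory of \eqref{eq:aux} that meets $K$ follows $X_0$, and lies in $\inn K$, at all later times.}
\end{equation}

\begin{definition}[Finitely branched function]\label{def:fb}
A function $V:\Ob\to\R$ is \emph{finitely branched} if each point of $\Ob$ has an open neighborhood $U\subset N$, with branches $W_1,\dots,W_r$ on $U$, such that
\begin{enumerate}[label=(\alph*),leftmargin=*]
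\item $V=\min_iW_i$ on $U\cap\Ob$;
\item $dW_i(x)\ne dW_j(x)$ for all $x\in U$ and $i\neq j$.
\end{enumerate}
The index $i$ is \emph{active} at $x\in U\cap\Ob$ if $W_i(x)=V(x)$.\tri
\end{definition}

These are particular locally finitely generated functions in the sense of \cite{DGTZ}. The next result says that a feedback prescribed only where such a function is differentiable is repulsive, whichever limit values are assigned elsewhere. Extending a feedback by limiting gradients goes back to \cite{Rif02}.

\begin{theorem}\label{thm:dense}
Let $(K,k_0)$ be a funnel, let $H$ be adapted and regular, and let $V$ be finitely branched. The set $D\subset\Omega$ of points where $V$ is differentiable is open and dense in $\Omega$. There are Borel maps $k:N\to\R^m$ such that
\[
k=k_0\ \text{ on }K,\qquad k=w^*(\cdot,dV)\ \text{ on }D,\qquad k(x)\text{ is a cluster value of $k|_D$ at each }x\in\Omega\setminus D .
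\]
For any such map, and $S:=\overline{\Omega\setminus D}$, the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Locally in $N$, the set $S$ lies in finitely many smooth hypersurfaces and $k$ is a selection of finitely many smooth maps. Moreover, $k$ is smooth on $N\setminus S$.
\item A solution of \eqref{eq:cl} starts at each point of $N$, and every solution in $N$ avoids $S$ for $t>0$.
\item Every solution in $N$ is a trajectory of \eqref{eq:aux} for a locally bounded control $u$, and $\frac{d}{dt}V(x(t))=-L(x(t),u(t))$ for almost every $t$ with $x(t)\in\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $U$ and $W_1,\dots,W_r$ as in Definition~\ref{def:fb}, and write $k_i:=k_{W_i}$, $X_i:=X_{W_i}$. If $x\in U\cap D$, then $dV(x)=dW_i(x)$ for every active $i$, so only one index is active. Conversely, if only $i$ is active at $x$, then $V=W_i$ near $x$. Hence $U\cap D$ is the disjoint union of the open sets $D_i\subset U\cap\Omega$ on which only $i$ is active. At each point of $S\cap U$ at least two indices are active, so $S\cap U$ lies in the hypersurfaces $\{W_i=W_j\}$, $i\ne j$. In particular $D$ is dense in $\Omega$.

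We now use the pigeonhole argument of \cite{DGTZ}. A sequence in $D$ converging to $x\in U\cap\Omega$ has a subsequence in a single $D_i$. The cluster values of $k|_D$ at $x$ are thus the vectors $k_i(x)$ with $x\in\overline{D_i}$, and taking the lexicographically smallest one gives a Borel map. For every admissible $k$,
\begin{equation}\label{eq:active}
\text{at each $x\in U\cap\Omega$ there is an active index $i$ with $k(x)=k_i(x)$.}
\end{equation}
On $U\cap K$, all the $k_i$ equal $k_0$. The map $k$ is clearly smooth on $D\cup\inn K$. If $x\in\Sigma\setminus S$, a small ball around $x$ meets $\Omega$ in a connected subset of $D$, hence of one $D_i$, and $k=k_i$ on the whole ball. This proves (a).

By \eqref{eq:active}, a solution is a trajectory of \eqref{eq:aux} whose control is $u=(k-k_0)/\sigma=u^*(\cdot,dW_i)$ in $\Omega$ and $u=0$ in $K$. Consider a solution in $U\cap\Omega$. The function $V(x(\cdot))$ is locally absolutely continuous. Let $t$ be an interior time at which it is differentiable and \eqref{eq:cl} holds, and take $i$ from \eqref{eq:active} at $x(t)$. The function $(W_i-V)(x(\cdot))$ has a minimum at $t$, so $\frac{d}{dt}V(x(t))=X_iW_i(x(t))$. With \eqref{eq:decrease}, this proves (c). With \eqref{eq:gap}, it gives, for every $j$,
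\begin{equation}\label{eq:mono}
\frac{d}{dt}(W_j-V)(x(t))=\frac{\sigma^2}{2\theta}\,|f^*d(W_j-W_i)|^2\ge0 .
\end{equation}

Suppose that a solution has $x(t_1)\in S$ with $t_1>0$. Choose $U$ around $x(t_1)$. By \eqref{eq:trap}, the solution lies in $U\cap\Omega$ on some interval $[t_0,t_1)$. Two indices $j\neq j'$ are active at $x(t_1)$. By \eqref{eq:mono} the nonnegative gaps $W_j-V$ and $W_{j'}-V$ are nondecreasing, so both vanish on $[t_0,t_1]$. Then \eqref{eq:mono} gives $f^*dW_j=f^*dW_i$, and hence $k=k_j$, at almost every time of this interval. The solution is therefore an integral curve of $X_j$ along which $W_{j'}-W_j=0$. Lemma~\ref{lem:rigid}(b) yields $dW_j=dW_{j'}$, a contradiction.

It remains to show that solutions exist. From a point of $K$ one follows $X_0$. From $x\in U\cap\Omega$ one follows $X_i$, for any active $i$. For $j\ne i$, the function $W_j-W_i$ is nonnegative at $x$, and it increases strictly along this curve by \eqref{eq:gap} and Lemma~\ref{lem:rigid}(b). The curve thus lies in $D_i$ for small $t>0$, and it solves \eqref{eq:cl}.
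\end{proof}

\section{Regular Hamiltonians and funnels}\label{sec:funnel}

\subsection{Generic running costs are regular}

The next proof counts codimensions in jet spaces, as in the genericity results for singular trajectories of \cite{CJT06,CJT08}. Here the vector fields are fixed, and only the cost is perturbed.

\begin{proposition}\label{prop:generic}
For any $O,g,\sigma,\theta$ as in Section~\ref{sec:branches}, there is a smooth $\varphi$ with $|\varphi|\le1$ for which $H$ is regular.
\end{proposition}

\begin{proof}
For a word $I=i_1\cdots i_l$, let $f_I:=[f_{i_1},[\dots,f_{i_l}]]$ and $h_I(x,\eta):=\inp{\eta}{f_I(x)}$. Suppose that $(x,p,\eta)$ violates Definition~\ref{def:regular}. Along this curve $\dot h_I=\sum_iw_i^*h_{iI}$. By H\"ormander's condition, there is a word whose function is not identically zero along the curve. A shortest such word has length at least two; write it as $i_0I$. Then $h_I\equiv0$, and the vector $\alpha:=(h_{iI})_{i=1}^m$ is nonzero at some time $t_0$. Hence
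\[
R(x,p,\eta):=\inp{w^*(x,p)}{\alpha(x,\eta)}
\]
vanishes identically along the curve, and so do all its time derivatives.

Work in a chart, and put $v:=f(x)w^*(x,p)$. The equations for $\dot x=v$ and $\dot\eta$ contain no derivatives of $\varphi$. The equation for $\dot p$ contains them only through the term $-\theta(d\varphi_0+\sum_iu_i^*d\hat\varphi_i)$. By induction, for $l\ge1$ the $l$-th time derivative of $R$ is a smooth function $R^l$ of $(x,p,\eta)$ and of the $l$-jet of $\varphi$ at $x$, of the form
\[
R^l=-\sigma\sum_i\alpha_iD^l\hat\varphi_i[v,\dots,v]
+\sigma^2\Big(D^l\varphi_0+\sum_iu_i^*D^l\hat\varphi_i\Big)[f\alpha,v,\dots,v]+\cdots,
\]
where the omitted terms involve only the $(l-1)$-jet. When $\sigma>0$, $v\ne0$ and $\alpha\neq0$, the displayed part is a nonzero linear function of $D^l\varphi(x)$. Indeed, if $f\alpha\ne0$ it depends on $D^l\varphi_0$, and if $f\alpha=0$ it depends on $D^l\hat\varphi_i$ for any $i$ with $\alpha_i\ne0$.

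Let $\nu:=3n+1$, and let $\cP$ be the space of polynomial maps $\R^n\to\R^{1+m}$ of degree at most $\nu$. Let $\cB$ be the set of $(x,p,\eta,P)$, with $P\in\cP$, such that
\[
\sigma>0,\qquad v\ne0,\qquad\alpha\ne0,\qquad R^1=\dots=R^\nu=0
\]
when the jet of $P$ at $x$ is substituted for that of $\varphi$. By the triangular structure just found, $\cB$ is a manifold of dimension $3n+\dim\cP-\nu<\dim\cP$. Countably many such manifolds arise, one for each word and each chart of a countable atlas. Write each as a countable union of compact sets $\cB'$. Let $T_x\varphi\in\cP$ denote the Taylor polynomial of $\varphi$ at $x$, and say that $\varphi$ \emph{avoids} $\cB'$ if no $(x,p,\eta,P)\in\cB'$ has $P=T_x\varphi$. Evaluating at $t_0$ above, we see that $H$ is regular if $\varphi$ avoids every $\cB'$.

The set $\Phi$ of smooth $\varphi$ with $|\varphi|\le1$ is completely metrizable for the topology of $C^\infty$ convergence on compact sets. The maps avoiding a given $\cB'$ form an open subset. To see that it is dense, it suffices to approximate those $\varphi$ with $\sup|\varphi|<1$. The smooth map $\cB\to\cP$, $(x,p,\eta,P)\mapsto P-T_x\varphi$, has an image of measure zero. Take a cutoff $\zeta$, compactly supported in the chart and equal to $1$ near the projection of $\cB'$, and take $P'\in\cP$ arbitrarily small and outside that image. Then $\varphi+\zeta P'\in\Phi$ avoids $\cB'$. Baire's theorem finishes the proof.
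\end{proof}

\subsection{Existence and enlargement of funnels}

The first funnel is a pencil of extremals converging to $\bar x$. The argument is close to the one giving smoothness of the distance along short geodesics without singular subarcs; see \cite{ABR18,ABB}.

\begin{lemma}\label{lem:horn}
There exists a funnel.
\end{lemma}

\begin{proof}
Let $O$ be a chart centered at $\bar x=0$. Take $\sigma=\theta=1$, $g=0$, and $\varphi$ from Proposition~\ref{prop:generic}. We have $H(0,0)>0$, and $H(0,\cdot)$ is unbounded below because some $f_i(0)$ is nonzero. So $H(0,p_0)=0$ for some $p_0$, and there $\inp{p_0}{H_p}=-L\ne0$. After a linear change of coordinates, $H_{p_n}(0,p_0)\ne0$. Write $x=(x',x_n)$. The method of characteristics gives branches $W_b$ on a fixed neighborhood of $0$, depending smoothly on $b$ in an open ball $B\subset\R^{n-1}$, with
\[
W_b(x',0)=\inp{b}{x'}.
\]
After shrinking $B$, the integral curves $\gamma_b$ of $X_{W_b}$ with $\gamma_b(0)=0$ are defined on a common interval $(-\varepsilon,0]$. Each is an injective immersion by \eqref{eq:decrease}. We claim that $E(t,b):=\gamma_b(t)$ is a diffeomorphism of $(-\varepsilon,0)\times B$ onto an open subset of $N$.

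Suppose that $\gamma_b(t)=\gamma_{b'}(t')=y$ with $t,t'<0$. By \eqref{eq:gap}, the function $G:=W_{b'}-W_b$ is nondecreasing along $\gamma_b$ and nonincreasing along $\gamma_{b'}$. Since $G(0)=0$, we get $G(y)=0$, and $G$ is constant on $\gamma_b([t,0])$. Lemma~\ref{lem:rigid}(b) gives $dG(0)=0$. Hence $b=b'$ and $t=t'$, so $E$ is injective.

Next, for $\xi\in\R^{n-1}\setminus\{0\}$ let $G_1:=\partial_bW_b[\xi]$ and $G_2:=\partial_b^2W_b[\xi,\xi]$. Apply \eqref{eq:gap} to $W_b$ and $W_{b+s\xi}$ and expand in $s$. This gives
\[
X_{W_b}G_1=0,\qquad X_{W_b}G_2=|f^*dG_1|^2 .
\]
Here $G_1(0)=G_2(0)=0$ and $dG_1(0)\ne0$. The first equation gives $(\partial_bW_b)(E(t,b))=0$. The second one and Lemma~\ref{lem:rigid}(a) give $G_2(\gamma_b(t))<0$ for $t<0$, so $\partial_b^2W_b$ is invertible at $E(t,b)$. Differentiating $(\partial_bW_b)(E(t,b))=0$ along a vector $(\tau,\xi)\in\ker dE$ shows that $\xi=0$, and then $\tau=0$. The claim follows.

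Let $b_0$ be the center of $B$ and, for a small $c>0$, set
\[
K:=E\big(\{(t,b): t<0,\ |b-b_0|^2\le c\,(t+\varepsilon/2)\}\big).
\]
Since $E(0,\cdot)=\bar x$, the set $K\cup\{\bar x\}$ is compact. So $K$ is closed in $N$ and has smooth boundary. Near $K$ define $k_0(E(t,b)):=-t\,k_{W_b}(E(t,b))$, and extend it to $N$ by a cutoff. In the coordinates $(t,b)$ we have $X_0=-t\,\partial_t$. The three properties of a funnel follow, since points of $K$ tend to $\bar x$ exactly when their coordinate $t$ tends to $0$.
\end{proof}

\begin{lemma}\label{lem:finger}
Let $(K,k_0)$ be a funnel, let $O\subset N$ be a connected open set meeting $K$, and let $O'\subset O$ be open and nonempty. There is a funnel $(K',k_0')$ such that $K'\supset K$ meets $O'$, $k_0'=k_0$ on $K$, and the two funnels agree outside a compact subset of $O$.
\end{lemma}

\begin{proof}
An open set that meets $K$ also meets $\inn K$. By the Chow--Rashevskii theorem there are nonempty open sets $O_0\subset O'$, $O_1,\dots,O_l\subset\inn K$ such that the flow of one of the fields $\pm f_i$ carries $O_{j-1}$ onto $O_j$ within $O$. By induction, it suffices to enlarge a funnel that meets $O_j$, but not $O_{j-1}$, to one that meets $O_{j-1}$. Let $Y=fe$, with $e\in\R^m$ constant, be the field concerned.

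The points of $O_{j-1}$ carried into $\inn K$ form a nonempty open set. By Sard's theorem, it contains a regular value $z$ of the map $(t,s)\mapsto\exp(-tY)(s)$, where $s\in\Sigma$. The orbit of $z$ therefore first meets $K$ transversally, at a point $s_0$ and a time $t_0>0$. For a small disc $\Delta\subset\Sigma$ around $s_0$ and a small $\delta$, this map gives coordinates $(t,s)\in(-\delta,t_0+\delta)\times\Delta$ on an open subset of $O$. In them $K=\{t\le0\}$ and $Y=-\partial_t$. Choose a smooth, compactly supported $\beta:\Delta\to[0,t_0+\delta)$ with $\beta(s_0)>t_0$, and let
\[
K':=K\cup\{t\le\beta(s)\}.
\]
This set has smooth boundary and contains $z$.

We have $X_0t<0$ on $\{t=0\}$, and $d\beta=0$ wherever $\beta=0$. By compactness there is $\varepsilon>0$ such that, for $s\in\supp\beta$,
\[
X_0t<0\ \text{ if }0\le t\le\varepsilon,\qquad X_0(t-\beta)<0\ \text{ if }t=\beta(s)\le\varepsilon .
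\]
Both inequalities hold everywhere for $Y$. Let $\zeta$ be a cutoff with values in $[0,1]$, compactly supported in the coordinate domain, equal to $0$ on $K$ and to $1$ on $\{\varepsilon\le t\le\beta(s)\}$. Put $k_0':=(1-\zeta)k_0+\zeta e$. Then $fk_0'$ points strictly into $K'$, and it decreases $t$ at a uniform rate on the compact set $\overline{K'\setminus K}$. Solutions starting in $K'$ thus enter $K$ within a bounded time, and $(K',k_0')$ is a funnel.
\end{proof}

Fix a smooth $\rho:N\to\R$ that equals the logarithm of the coordinate norm in a chart centered at $\bar x$, near $\bar x$, and for which all sets $\{\rho\le c\}\cup\{\bar x\}$ are compact. For $j\in\Z$ put
\[
\Gamma_j:=\{\rho=j\},\qquad A_j:=\{|\rho-j|<1/4\}.
\]

\begin{proposition}\label{prop:funnel}
There is a funnel such that, for each $j\in\Z$, the set $K$ meets every connected component of $A_j$ that meets $\Gamma_j$.
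\end{proposition}

\begin{proof}
Start with the funnel of Lemma~\ref{lem:horn}. For all $j$ up to some $j_0$, the set $A_j$ is a connected spherical shell crossed by a solution in $K$, so the property holds. Suppose that it holds for $j-1$. Only finitely many components $A$ of $A_j$ meet the compact set $\Gamma_j$. For each, let $O$ be the component of $\{\rho>j-5/4\}$ containing $A$. A curve in $N$ from $A$ towards $\bar x$, stopped on first meeting $\Gamma_{j-1}$, stays in $O$. Hence $O$ contains a component of $A_{j-1}$ that meets $\Gamma_{j-1}$, and so $O$ meets $K$. Apply Lemma~\ref{lem:finger} with $O'=A$.

Stage $j$ changes nothing on $\{\rho\le j-5/4\}$, so the process stabilizes on each sublevel set of $\rho$. Every compact subset of the limit set $K$ lies in one of the intermediate funnels, on which the feedback is never changed again. Nothing is changed near $\bar x$. The limit is therefore a funnel.
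\end{proof}

\section{Global piecewise structure of a value function}\label{sec:global}

Fix the funnel of Proposition~\ref{prop:funnel}, put $g=k_0$, and fix a smooth $\sigma:N\to[0,1]$ whose zero set is $K$. A \emph{path} from $x\in\Ob$ is a trajectory $\gamma:[0,T]\to N$ of \eqref{eq:aux}, together with its control $u\in L^2$, such that $\gamma(0)=x$ and $\gamma(T)\in\Sigma$. By \eqref{eq:trap}, it lies in $\Omega$ before time $T$. Its running cost is $J(\gamma):=\int_0^TL(\gamma,u)\,dt$. For a continuous $\psi:\Sigma\to[0,1]$, let
\[
V_\psi(x):=\inf\{J(\gamma)+\psi(\gamma(T)):\gamma\text{ is a path from }x\}.
\]

\begin{theorem}\label{thm:value}
There exist $\theta$, $\varphi$ and $\psi$ such that $H$ is regular and $V_\psi$ is finitely branched. Moreover, a minimizing path starts at each $x\in\Ob$, and every minimizing path satisfies $|\rho(\gamma(t))-\rho(x)|\le2$ for all $t$.
\end{theorem}

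We will take for $\psi$ a locally finite minimum of quadratic functions. Approximations of this kind are familiar in the construction of feedbacks \cite{Rif05,AB07}. Applying one to the terminal cost, and not to the value function, keeps every piece an exact branch.

\begin{proof}
\emph{Step 1: Choice of the running cost.}
Let $O\subset N$ be a connected open set meeting $K$, and let $x\in O\cap\Omega$. Then there is a path from $x$ inside $O$ with bounded control. Indeed, join $x$ to $K$ within $O$ by arcs of the fields $\pm f_i$, and stop shortly before the first point of $K$. This part lies in a compact subset of $\Omega$, so it is generated by the bounded control $u=(w-k_0)/\sigma$. Then finish with $u=0$, using the transversality of $X_0$. For $x\in\Sigma$ there is the trivial path.

If the control of a path is continued by zero, the trajectory enters $\inn K$. The same control therefore gives paths from all nearby points of $\Ob$, with nearby duration, endpoint and cost. Two facts follow. First, every $V_\psi$ is finite and upper semicontinuous. Second, by Proposition~\ref{prop:funnel} and compactness, there are constants $c_j>0$ such that each point of $\Gamma_j\cap\Ob$ has a path inside $A_j$ with $\int(1+|u|^2)\,dt\le c_j$.

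Let $B_j:=\{j+1/3\le\rho\le j+2/3\}$. The compact sets $\overline{A_j}$ and $B_j$, $j\in\Z$, are pairwise disjoint and form a locally finite family. We can thus choose a smooth $\theta>0$ with
\[
5c_j\theta\le1\ \text{ on }A_j,\qquad
\tfrac14\theta\,(1+|u|^2)\ge9\,|\inp{d\rho}{F(\cdot,u)}|\ \text{ on }B_j,\text{ for all }u .
\]
Take $\varphi$ from Proposition~\ref{prop:generic}. By \eqref{eq:Lbounds}, each point of $\Gamma_j\cap\Ob$ has a path in $A_j$ with $J\le1$, while crossing any $B_j$ costs at least $3$.

\smallskip
\emph{Step 2: Existence and confinement of minimizers.}
Define the compact sets
\[
C_j:=\Ob\cap\{j\le\rho\le j+1\},\qquad Q_j:=\{j-1\le\rho\le j+2\}.
\]
A path from $C_j$ that leaves $Q_j$ meets $\Gamma_j\cup\Gamma_{j+1}$ and afterwards crosses $B_{j-1}$ or $B_{j+1}$. Its part after the first meeting costs at least $3$. This part can be replaced by a path in $Q_j$ whose cost, including $\psi$, is at most $2$. So only paths in $Q_j$ matter, and all minimizers from $C_j$ lie in $Q_j$. This gives the bound on $\rho$.

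On $Q_j$, \eqref{eq:Lbounds} bounds $T$ and $\|u\|_{L^2}$ in terms of $J$. As $F$ is affine and $L$ is convex in $u$, a minimizer is obtained from a minimizing sequence by taking a weak limit of the controls and a uniform limit of the trajectories. Finally, for every $\psi$ we have $V_\psi\le\bar V_j$ on $C_j$, where $\bar V_j:=1+\max_{C_j}V_0$ and $V_0$ is the value function for $\psi=0$.

\smallskip
\emph{Step 3: Characteristics.}
For $a\in\R^{n'}$ and $s\in\Sigma$, let $q_a(s):=\frac12|s-a|^2$. On $K$ we have $H(x,p)=\inp{p}{X_0(x)}+\ell(x)$, where $\ell:=\min_uL(\cdot,u)$. By transversality there is a unique $\pi_a(s)\in T_s^*M$ that restricts to $dq_a$ on $T_s\Sigma$ and satisfies $H(s,\pi_a(s))=0$.

The \emph{characteristic} $(T,s,a)$ is the extremal of duration $T$ that ends at $(s,\pi_a(s))$, with control $u^*$. Denote its initial point by $E_a(T,s)$ and its running cost by $J_a(T,s)$. These are smooth functions on an open set of triples; negative $T$ is allowed. Since $H=0$ along a characteristic, $\inp{p}{\dot x}=-L$, and its velocity never vanishes.

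Consider a smooth family of trajectories of \eqref{eq:aux} ending on $\Sigma$, one of which is a characteristic $(T,s,a)$ with covector $p$. Write $\delta$ for the derivative with respect to the parameter at this member. We have $\frac{d}{dt}\inp{p}{\delta x}=-L_x\delta x-L_u\delta u$, and the variation of the endpoint is $\delta x(T)+F\,\delta T\in T_s\Sigma$. The terms in $\delta T$ add up to $H\,\delta T=0$, and we obtain
\begin{equation}\label{eq:firstvar}
\delta\big(J+q_a(\text{endpoint})\big)=\inp{p(0)}{\delta x(0)} .
\end{equation}
Call $(T,s,a)$ \emph{nonfocal} if $E_a$ is a local diffeomorphism at $(T,s)$. This is always so when $T=0$. Near a nonfocal triple, \eqref{eq:firstvar} shows that $(J_a+q_a)\circ E_a^{-1}$ is a branch, whose differential is the initial covector of the characteristic.

We claim that \emph{if a minimizer for $\psi$ ends at $s$ at time $T$, and $\psi\le q_a$ with equality at $s$, then it is the characteristic $(T,s,a)$}. Such a path $\gamma$ also minimizes $J+q_a$. Let $\Psi$ solve $X_0\Psi=-\ell$ near $s$, with $\Psi=q_a$ on $\Sigma$. Continue $\gamma$ up to a time $T_1$ slightly larger than $T$, with the control $-\hat\varphi(\gamma)$, for which $L=\ell$. Any $L^2$-close control $u'$ produces a trajectory $\gamma'$ that meets $\Sigma$ at a time $T'$ close to $T$ and then follows $X_0$. Hence
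\[
\int_0^{T_1}L(\gamma',u')\,dt+\Psi(\gamma'(T_1))\ \ge\ \int_0^{T'}L(\gamma',u')\,dt+q_a(\gamma'(T'))\ \ge\ J(\gamma)+q_a(s),
\]
with equality for the control of $\gamma$. Thus $\gamma$ is a local minimizer of a problem with fixed time and free endpoint. The vanishing of its first variation says that $u=u^*(\gamma,p)$, where $(\gamma,p)$ is an extremal with $p(T_1)=d\Psi$. As $\Psi$ is a branch in $\inn K$, we have $p=d\Psi$ on $[T,T_1]$. So $p(T)=\pi_a(s)$, as claimed.

\smallskip
\emph{Step 4: If the characteristic $(T,s,s)$ is a minimizer for $\psi=0$, then it is nonfocal.}
Fix $a=s$ and suppose the contrary. There is a curve $(T_\epsilon,s_\epsilon)$ through $(T,s)$, with nonzero velocity at $\epsilon=0$, such that $x_\epsilon:=E_a(T_\epsilon,s_\epsilon)$ has $x_0'=0$. Since $\partial_TE_a\ne0$, necessarily $s_0'\neq0$. Let $u_\epsilon$ be the control of the characteristic $(T_\epsilon,s_\epsilon,a)$, continued slightly beyond $T_\epsilon$ along the extremal.

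For $y$ near $x_0$, the control $u_\epsilon$ generates a path from $y$. By transversality, its endpoint $e(\epsilon,y)$ and its total cost $c(\epsilon,y):=J+q_a(e(\epsilon,y))$ are smooth. By \eqref{eq:firstvar}, $(\partial_\epsilon c)(\epsilon,x_\epsilon)=0$ for all small $\epsilon$. Differentiating and using $x_0'=0$, we get $\partial_\epsilon^2c(0,x_0)=0$. Therefore
\[
c(\epsilon,x_0)=c(0,x_0)+O(\epsilon^3)=V_0(x_0)+O(\epsilon^3).
\]
Also $e(\epsilon,x_0)=e(\epsilon,x_\epsilon)+O(\epsilon^2)=s+\epsilon s_0'+O(\epsilon^2)$. The path from $x_0$ with control $u_\epsilon$ thus has running cost
\[
c(\epsilon,x_0)-q_s(e(\epsilon,x_0))=V_0(x_0)-\tfrac12\epsilon^2|s_0'|^2+O(\epsilon^3).
\]
For small $\epsilon\ne0$ this is less than $V_0(x_0)$, a contradiction.

\smallskip
\emph{Step 5: Choice of the terminal cost.}
Let $Z_j$ be the set of characteristics $(T,s,a)$ that lie in $Q_j$ and satisfy $T\ge0$, $|a-s|\le1$ and $J_a(T,s)\le\bar V_j$. On $Z_j$, both $T$ and $\|u\|_{L^2}$ are bounded. The adjoint equation gives $|\dot p|\le C(1+|u|)|p|+C(1+|u|^2)$, so the covectors are bounded as well. These extremals therefore stay in a compact subset of $T^*N$, and $Z_j$ is compact. The function
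\[
d(T,s,a):=|a-s|+J_a(T,s)-V_0(E_a(T,s))
\]
is nonnegative and lower semicontinuous on $Z_j$. By Step 4 it is positive on the compact subset of focal triples. Hence there is $\delta_j\in(0,1)$ such that all triples of $Z_j$ with $d<2\delta_j$ are nonfocal. Decrease $\delta_j$ so that, for every $s\in\Sigma\cap Q_j$,
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\delta_j<|s-\bar x|/2$;
\item the orthogonal projection onto $T_s\Sigma$ is injective on $\{a\in\Sigma:|a-s|<\delta_j\}$.
\end{enumerate}
Choose a finite subset of $\Sigma\cap Q_j$ that comes within distance less than $\delta_j$ of every point of $\Sigma\cap Q_j$. The union $\Lambda$ of these sets over $j\in\Z$ is locally finite in $N$. Define
\[
\psi(s):=\tfrac12\dist(s,\Lambda)^2=\min_{a\in\Lambda}q_a(s),\qquad V:=V_\psi .
\]
By (i), the minimum is attained, and only finitely many $a$ attain it for some $s\in\Sigma\cap Q_j$. Note that $\psi<\delta_j$ on $\Sigma\cap Q_j$.

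For $x\in\Ob$, let $\cT(x)$ be the set of characteristics with
\[
T\ge0,\qquad a\in\Lambda,\qquad E_a(T,s)=x,\qquad J_a(T,s)+q_a(s)=V(x).
\]
It is nonempty by Steps 2 and 3. Its elements are minimizers with $q_a(s)=\psi(s)$. If $x\in C_j$, they belong to $Z_j$ and satisfy $|a-s|<\delta_j$. A minimizer from $x$ for zero terminal cost also ends in $Q_j$, so $J_a(T,s)\le V(x)<V_0(x)+\delta_j$. Thus $d<2\delta_j$, and \emph{every element of $\cT(x)$ is nonfocal}.

\smallskip
\emph{Step 6: $V$ is finitely branched.}
Suppose that $x_l\to x$ in $\Ob$, and pick a triple in each $\cT(x_l)$. By Step 5 a subsequence converges, with $a$ constant. The limit is a path from $x$, and its total cost is at most $V(x)$ by upper semicontinuity. So the limit belongs to $\cT(x)$.

In particular $\cT(x)$ is compact. It is also discrete, because its elements are nonfocal. It therefore consists of finitely many triples $(T_i,s_i,a_i)$, $i=1,\dots,r$. Let $W_i$ be the branch that the $i$-th triple defines near $x$. For $y\in\Ob$ near $x$, the number $W_i(y)$ is the running cost of a path from $y$ plus a terminal cost $q_{a_i}\ge\psi$. (If $T_i=0$, the duration is still nonnegative, since small negative durations give points of $\inn K$.) Hence $W_i(y)\ge V(y)$. By the previous paragraph, each element of $\cT(y)$ is close to one of the $r$ triples and has the same $a$. So equality holds for some $i$, and $V=\min_iW_i$ near $x$.

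Finally, suppose that $dW_i(x)=dW_{i'}(x)$. The two extremals then coincide, so by \eqref{eq:trap} they have the same duration and the same endpoint $s$. Moreover $\pi_{a_i}(s)=\pi_{a_{i'}}(s)$, which means that $a_i-a_{i'}$ is orthogonal to $T_s\Sigma$. By (ii), $a_i=a_{i'}$, and hence $i=i'$. The differentials are thus pairwise distinct at $x$, and by continuity near $x$.
\end{proof}

\section{Application to feedback stabilization}\label{sec:appl}

\subsection{Stability of the closed loop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the funnel of Proposition~\ref{prop:funnel}, the function $V$ of Theorem~\ref{thm:value}, and a feedback $k$ on $N$ given by Theorem~\ref{thm:dense}. Consider a solution starting at $x\in C_j\cap\Omega$. While it is in $\Omega$, Theorem~\ref{thm:dense}(c) gives
\[
V(x(t))+\int_0^tL\,dt'=V(x).
\]
Following it up to time $t$ and then taking a minimizer from $x(t)$ therefore produces a minimizer from $x$. So the solution stays in $Q_j$ during this phase. Since $V\ge0$, \eqref{eq:Lbounds} shows that the phase lasts at most $4\bar V_j/\min_{Q_j}\theta$. The map $k$ is bounded on $Q_j$ and a solution starts at every point, so every maximal solution reaches $\Sigma\cap Q_j$. From then on it follows $X_0$, by \eqref{eq:trap}.

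Thus all maximal solutions in $N$ are defined on $[0,\infty)$ and tend to $\bar x$. Since $\rho$ increases by at most $2$ in the first phase, property (c) of the funnel gives stability. The bounds above and property (b) show that solutions from a compact subset of $N$ remain in a compact subset of $M$ and converge uniformly.

It remains to extend the feedback to $\bar x$. Choose a smooth $\mu:N\to(0,1]$ with $\mu(x)|k(x)|\le|x-\bar x|$, replace $k$ by $\mu k$, and give it the value $0$ at $\bar x$. By Gronwall's inequality, no solution leaves $\bar x$ or reaches it in finite time. In $N$, the new solutions are the old ones run more slowly. So completeness, stability, and parts (a) and (b) of Theorem~\ref{thm:dense} are preserved.

Given a compact $Q\subset M$ and a neighborhood $U$ of $\bar x$, choose an open neighborhood $U'$ of $\bar x$ from which solutions remain in a compact subset of $U$. The old solutions from $Q\setminus U'$ reach $U'$ within a bounded time, and until then they stay in a compact subset of $N$. There $\mu$ has a positive minimum, so the new solutions also reach $U'$ within a bounded time. Hence $\bar x$ is UGAS.
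\end{proof}

\subsection{Distributions and local stabilization}

The theorem contains both the setting of \cite{RT09} and that of \cite{Rif06}.

\begin{corollary}
\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Every smooth bracket-generating distribution on $M$ has a smooth repulsive stabilizing section at every point, with a singular set of Hausdorff dimension at most $n-1$.
\item If smooth vector fields on $\R^n$, $n\ge2$, satisfy H\"ormander's condition at the origin only, then there is an SRS feedback on a ball around the origin.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a), span the distribution by finitely many global sections $f_i$ and take the section $fk$. In (b), H\"ormander's condition holds on a small ball, which we take as $M$.
\end{proof}

\begin{example}[The kinematic car]\label{ex:engel}
On $\R^4$, let $f_1=\partial_1$ and $f_2=\partial_2+x_1\partial_3+x_3\partial_4$. This is the chained form of the kinematic car, and the two fields span an Engel distribution. The integral curves of $f_1$ are singular, and their short arcs are minimizing for every metric \cite{LS95}. So the hypothesis of \cite{RT09} fails for every metric, and the dimension is beyond \cite{Rif06}. Theorem~\ref{thm:main} provides a global SRS feedback.\tri
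\end{example}

\begin{remark}
A solution starting in $N\setminus S$ stays in an open set where the closed loop is smooth. It is therefore the only solution from that point, also in the sense of Filippov. This is consistent with \cite{Rya94,CR94}, because Filippov solutions starting in $S$ may remain there.\tri
\end{remark}

\section{Conclusions}

We proved that H\"ormander's condition is enough for smooth repulsive stabilization of driftless systems, with no assumption on the dimension, the rank or the singular minimizers. A Lyapunov function with locally finitely many pieces allowed us to prescribe the feedback only on a dense set, and a common Hamilton--Jacobi equation for the pieces took the place of inner semicontinuity. The construction uses a generic choice of cost and gives no explicit formula. It does not bound the number of pieces near the target, and it does not cover systems with drift.

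\end{document}
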